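\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newcommand\g{\mathfrak g}
\newcommand\ga{\widehat{\mathfrak g}}
\newcommand\n{\mathfrak n}
\newcommand\p{\mathfrak p}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\K{\mathcal K}
\newcommand\vac{{\bf 1}}
\newcommand\gr{\operatorname{gr}}
\newcommand\ch{\operatorname{ch}}
\newcommand\Ker{\operatorname{Ker}}
\newcommand\Sing{\operatorname{Sing}}
\newcommand\Vir{\operatorname{Vir}}

\begin{document}
\title[Hodge decompositions and graded unitarity]{Hodge decompositions of affine vertex algebras and graded unitarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

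\begin{abstract}
We show that a simple affine vertex algebra of any real non-critical level has a unique orthogonal decomposition into subspaces on which the invariant Hermitian form is definite, with alternating signs, such that the currents connect only neighbouring subspaces. The proof is an induction based on Kostant's Laplacian. We then prove graded unitarity, the positivity property predicted by four-dimensional superconformal field theory, for three families: the affine vertex algebras of the Deligne exceptional series at the collapsing level $-h^\vee/6-1$, the affine vertex algebras of $sl(2)$ at all negative boundary admissible levels, and the Virasoro minimal models of type $(2,u)$. We also prove that a vertex algebra with such a decomposition is completely reducible over the conformally embedded affine subalgebra of a simple Lie algebra.
\end{abstract}

\maketitle
\tableofcontents

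\section{Introduction}

Let $\g$ be a simple finite dimensional complex Lie algebra, with highest root $\theta$ and dual Coxeter number $h^\vee$. Let $V_k(\g)$ be the simple affine vertex algebra of real level $k\neq-h^\vee$, and let $W_k(\g,\theta)$ be the simple minimal $W$-algebra. In \cite{AKMPP1}, \cite{AKMPP2}, Adamovi\'c, Kac, M\"oseneder Frajria, Papi and Per\v se found the levels at which $W_k(\g,\theta)$ collapses to its affine subalgebra or is a conformal extension of it, and they decomposed many of these extensions. Most of these vertex algebras are not unitary, so that complete reducibility had to be extracted from fusion rules.

Several of them are nevertheless attached to \emph{unitary} four-dimensional superconformal field theories \cite{BLL}, \cite{BR}. Examples are the algebras $V_k(\g)$ of type $E$ with $W_k(\g,\theta)=\C$, the algebra $W_{-8/3}(sl(4),\theta)$, and the $N=4$ algebra of central charge $-9$. Physics therefore predicts that their indefinite Hermitian forms conceal a positive definite one. Ardehali, Beem, Lemos and Rastelli \cite{ABLR} made this prediction precise. For purely even algebras with integer gradings, and with the standard normalization of the stress tensor, it reads as follows.

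\begin{defi}\label{def-gu}
Let $V=\bigoplus_{n\in\Z_{\ge0}}V_n$ be a vertex operator algebra with $V_0=\C\vac$ and Virasoro vector $\omega$. Assume that $V$ has an antilinear involution and a corresponding nondegenerate invariant Hermitian form \cite{KMP}, with $(\vac,\vac)=1$. An \emph{$R$-filtration} is a filtration $0=F_{-1}\subset F_0\subset F_1\subset\cdots$ by graded subspaces, stable under the involution, such that
\begin{enumerate}
\item[(a)] $F_0=\C\vac$, $\omega\in F_1$, and $V_n\subset F_n$;
\item[(b)] if $a\in F_p$ and $b\in F_r$, then $a_{(n)}b\in F_{p+r}$ for all $n$, and $a_{(n)}b\in F_{p+r-1}$ for $n\ge0$;
\item[(c)] the form is nondegenerate on each $F_R$, and $(-1)^R(\cdot,\cdot)$ is positive definite on $F_R\cap F_{R-1}^\perp$.
\end{enumerate}
We say that $V$ is \emph{graded unitary} if it has an $R$-filtration.
\end{defi}

Necessary conditions for graded unitarity have been obtained from Kac determinants, under an assumption on the shape of the filtration \cite{ABLR}, \cite{BK}, \cite{Kul}. For the Virasoro algebra they leave only the central charges $c_{2,u}$, and for $sl(2)$ only the boundary admissible levels. In the positive direction, Beem and Garner \cite{BG} proved that graded unitarity is preserved by BRST reduction. This covers the algebras built from free fields by gauging. As far as we know, the property had not been proved for the algebra of any interacting theory without a Lagrangian, not even for the Lee--Yang model.

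Our first result produces the filtration, and proves (c), at every real level. Let $L_k(\lambda)$ be the irreducible $\ga$-module of level $k$ whose top component is the finite dimensional $\g$-module of highest weight $\lambda$. We give it the contravariant Hermitian form which is positive on the top component.

\begin{theorem}\label{main-hodge}
Let $k\ne-h^\vee$ be real and let $M=L_k(\lambda)$. There is a unique orthogonal decomposition $M=\bigoplus_{R\in\Z_{\ge0}}M^R$ into graded $\g$-submodules such that $M^0$ contains the top component and
\begin{enumerate}
\item $(-1)^R(\cdot,\cdot)$ is positive definite on $M^R$;
\item $x_{-m}M^R\subset M^R\oplus M^{R+1}$ for all $x\in\g$ and $m>0$.
\end{enumerate}
If $V=V_k(\g)$ has an $R$-filtration, then it is given by $F_R=\bigoplus_{p\le R}V^p$.
\end{theorem}

We call this the \emph{Hodge decomposition}. It is computed by an explicit recursion on the conformal weight (Lemma \ref{kahler}). Graded unitarity of $V_k(\g)$ thus becomes the question whether one canonical filtration satisfies (a) and (b). We answer it by passing to the minimal $W$-algebra.

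\begin{theorem}\label{main-gu}
The following vertex algebras are graded unitary:
\begin{enumerate}
\item $V_k(\g)$ for $k=-\frac{h^\vee}{6}-1$ and $\g$ of type $A_1$, $A_2$, $G_2$, $D_4$, $F_4$, $E_6$, $E_7$, $E_8$;
\item $V_k(sl(2))$ for $k=-2+\frac2u$, where $u\ge3$ is odd;
\item the simple Virasoro vertex algebra $\Vir_{2,u}$ of central charge $c_{2,u}=1-\frac{3(u-2)^2}{u}$, where $u\ge5$ is odd. Here $F_R$ is spanned by the vectors $L_{-n_1}\cdots L_{-n_r}\vac$ with $r\le R$.
\end{enumerate}
\end{theorem}

The levels in (1) are collapsing levels with $W_k(\g,\theta)=\C$. In type $E$ they give the algebras of the Minahan--Nemeschansky theories. Parts (2) and (3) concern two infinite series of Argyres--Douglas theories, and show that all the candidates left by \cite{ABLR} for $sl(2)$ and for the Virasoro algebra are indeed graded unitary. In Section \ref{sect-conf} we return to conformal embeddings. There the Hodge decomposition takes the place of unitarity in proving complete reducibility, and it yields three more graded unitary algebras.

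Theorem \ref{main-hodge} is proved in Section \ref{sect-hodge}. We split the Chevalley--Eilenberg differential into two pieces, whose Laplacians differ by Kostant's scalar. The resulting identities in low conformal weight determine the decomposition in the next weight. In Section \ref{sect-crit} a positivity argument shows that $(e_\theta)_{-1}$ acts injectively on $\gr V_k(\g)$ for $k<0$. Hence (b) can be tested after inverting this operator, and this gives Theorem \ref{main-gu} (1). Part (2) requires the character of the Hodge decomposition, which we find in Section \ref{sect-sl2}. Part (3) is deduced from that character by a coset construction in Section \ref{sect-vir}.

We have borrowed several ideas. The shape of Theorem \ref{main-hodge} was suggested by the conjecture of Schmid and Vilonen on signs along Hodge filtrations \cite{SV}, \cite{DV}, though we use no geometry. Localization at $e_\theta$ is inspired by \cite{BMR}. The formula of Section \ref{sect-sl2} is modelled on the Macdonald index proposed by Song \cite{So}. The K\"ahler identities in Section \ref{sect-vir} are those of \cite{FGZ} and \cite{BG}. We repeat their proof because the modules we need are not graded unitary.

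Some questions remain open. We do not prove (b) at a general boundary admissible level of higher rank, nor graded unitarity of $W_{-8/3}(sl(4),\theta)$. In cases (1) and (2) we do not decide whether $\gr V_k(\g)$ is generated by the currents and $\omega$.

\vskip5pt
{\bf Notation.} Hermitian forms are antilinear in the first argument. We write $\{X,Y\}=XY+YX$, $(a)_n=\prod_{i=0}^{n-1}(1-aq^i)$, and $(a,b,\dots)_n=(a)_n(b)_n\cdots$.

\section{Preliminaries}

\subsection{Hermitian modules}
Normalize the invariant form of $\g$ by $(\theta|\theta)=2$. Let $x\mapsto x^*$ be the antilinear anti-involution equal to $-1$ on a compact real form. Choose an orthonormal basis $J^a$ with $(J^a)^*=J^a$, and write $[J^a,J^b]=i\sum_cf^{abc}J^c$. The constants $f^{abc}$ are real and totally antisymmetric. Put $x_n=x\otimes\zeta^n\in\ga$, and
$$\kappa=k+h^\vee,\qquad c_\mu=(\mu|\mu+2\rho),\qquad \n=\zeta^{-1}\g[\zeta^{-1}].$$
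We always assume that $\kappa$ is real and nonzero. The Sugawara operators are denoted by $L_n$.

A \emph{module} is a $\ga$-module $M=\bigoplus_{h\in h_0+\Z_{\ge0}}M_h$ of level $k$, with $h_0$ real, $\dim M_h<\infty$ and $x_nM_h\subset M_{h-n}$. It is \emph{conformal} if $L_0=h$ on $M_h$. It is \emph{Hermitian} if it has a nondegenerate Hermitian form for which the $M_h$ are mutually orthogonal and $(x_nv,w)=(v,(x^*)_{-n}w)$. The modules $L_k(\lambda)$ are conformal and Hermitian. On $V_k(\g)=L_k(0)$ the form is the invariant one attached to the involution $x_n\mapsto-(x^*)_n$.

\subsection{Kostant's Laplacian}
Let $M$ be a Hermitian module. Give $\n$ the inner product for which the $J^a_{-m}$ are orthonormal. Let $\K_i=\bigwedge^i\n\otimes M$, with the Chevalley--Eilenberg differential $d:\K_{i+1}\to\K_i$ normalized by $d(x\otimes v)=xv$. Its adjoint $d^*$ is the differential computing $H^\bullet(\zeta\g[\zeta],M)$. In particular $d^*v=\sum_{a,\,m>0}J^a_{-m}\otimes J^a_mv$ for $v\in M$. Kostant's formula (\cite{GL}, \cite[\S3.4]{Ku}) is
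\begin{equation}\label{kostant}
dd^*+d^*d=\kappa(L_0+N)-\tfrac12\mathrm{Cas}.
\end{equation}
Here $L_0$ acts on $M$, $N$ is the grading operator of $\bigwedge\n$ (with $x_{-m}$ of degree $m$), and $\mathrm{Cas}$ is the Casimir operator of $\g$ on $\K$. It is a formal identity and holds for every module.

Let $\K(h,\mu)$ be the $\g$-isotypic component of highest weight $\mu$ in the part of $\K$ of total weight $h$. It is a finite dimensional subcomplex. If $M$ is conformal, then \eqref{kostant} acts on it by the scalar
$$\Box=\Box(h,\mu)=\kappa h-\tfrac12c_\mu.$$

\subsection{Minimal $W$-algebras}\label{sub-min}
Let $e$ be a highest root vector with $(e|e^*)=1$, so that $[e,e^*]=\theta^\vee$. The element $\eta=\frac12\theta^\vee$ defines the minimal gradation $\g=\bigoplus_{|j|\le1}\g_j$. Put
$$\p=\C\eta\oplus\g_{1/2}\oplus\C e,\qquad \psi=(e^*|\,\cdot\,).$$
The form $\psi([\cdot,\cdot])$ is nondegenerate on the subalgebra $\p$, and pairs $\p\cap\g_j$ with $\p\cap\g_{1-j}$. The equations $y=\psi(y)$, $y\in\p$, cut out the Slodowy slice at $e^*$.

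Write $R_V=V/C_2(V)$. For $k\notin\Z_{\ge0}$ the Hamiltonian reduction of $V_k(\g)$ is $W_k(\g,\theta)$ \cite{Ar1}, and therefore, by \cite{Ar2},
\begin{equation}\label{slice}
R_{V_k(\g)}\big/\big(y-\psi(y):y\in\p\big)\cong R_{W_k(\g,\theta)}.
\end{equation}
In case (1) of Theorem \ref{main-gu} we have $W_k(\g,\theta)=\C$ \cite{AM}, \cite{AKMPP1}. In case (2) we have $W_k(sl(2),\theta)=\Vir_{2,u}$. So in both cases the left hand side of \eqref{slice} is $\C[T]/(T^s)$, where $T$ is the class of $\omega$. Here $s=1$ in case (1), and $u=2s+1$ in case (2).

\subsection{The Andrews--Gordon basis}\label{sub-ag}
Let $\mathcal B_s$ be the set of partitions $\pi=(\pi_1\ge\dots\ge\pi_r\ge2)$ with $\pi_i-\pi_{i+s-1}\ge2$ whenever both parts exist. Put $l(\pi)=r$ and $L_{-\pi}=L_{-\pi_1}\cdots L_{-\pi_r}$. By \cite{FF}, the vectors $L_{-\pi}\vac$, $\pi\in\mathcal B_s$, form a basis of $\Vir_{2,2s+1}$. Also, the monomials $\prod_i\partial^{\pi_i-2}T$ span the differential algebra $\C[T,\partial T,\dots]/(\partial^nT^s:n\ge0)$. By \cite[Ch.~7]{An},
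\begin{equation}\label{AG}
\begin{split}
G_s&:=\sum_{\pi\in\mathcal B_s}t^{l(\pi)}q^{|\pi|}\\
&=\frac1{(tq)_\infty}\sum_{m\ge0}(-1)^mt^{sm}q^{(2s+1)\frac{m(m+1)}2-m}(1-tq^{2m+1})\frac{(tq)_m}{(q)_m}.
\end{split}
\end{equation}

\section{Hodge decompositions and proof of Theorem \ref{main-hodge}}\label{sect-hodge}

\subsection{The two Laplacians}
A \emph{Hodge decomposition} of a Hermitian module $M$ is an orthogonal decomposition $M=\bigoplus_{R\in\Z_{\ge0}}M^R$ into graded $\g$-submodules satisfying (1) and (2) of Theorem \ref{main-hodge}. We call $R$ the \emph{degree}, and put $F_R=\bigoplus_{p\le R}M^p$. By adjointness, $x_mM^R\subset M^R\oplus M^{R-1}$ for $m>0$. Tensor products of Hodge decompositions are Hodge decompositions.

Extend the degree to $\K$ by giving $\bigwedge\n$ degree $0$. Let $\langle\cdot,\cdot\rangle$ be the positive definite form equal to $(-1)^R(\cdot,\cdot)$ in degree $R$, and let $\dagger$ denote the adjoint with respect to it. Then
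$$d=A+B,\qquad d^*=A^\dagger-B^\dagger,$$
where $A$ has degree $0$ and $B$ has degree $1$. From $d^2=0$ we get
\begin{equation}\label{rel1}
A^2=B^2=\{A,B\}=0.
\end{equation}
Put $\Delta_A=\{A,A^\dagger\}$ and $\Delta_B=\{B,B^\dagger\}$. If $M$ is conformal, the homogeneous components of \eqref{kostant} on $\K(h,\mu)$ are
\begin{equation}\label{rel2}
\{A^\dagger,B\}=\{A,B^\dagger\}=0,\qquad \Delta_A-\Delta_B=\Box.
\end{equation}
Let $\Sing M$ be the space of vectors killed by $\zeta\g[\zeta]$, and put $M_{h,\mu}=\K_0(h,\mu)$.

\begin{lemma}\label{kahler}
Let $M$ be a conformal Hermitian module with a Hodge decomposition.
\begin{enumerate}
\item The complex $\K(h,\mu)$ is exact for $A$ if $\Box>0$, and for $B$ if $\Box<0$. If $\Box=0$, the space $\mathcal H=\Ker\Delta_A=\Ker\Delta_B$ maps isomorphically onto the homology of each of $A$, $B$ and $d$.
\item $\Sing M$ is graded by the degree, and $M=\Sing M\oplus\n M$.
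\item We have
$$F_R\cap M_{h,\mu}=\begin{cases}\{v\in M_{h,\mu}: x_mv\in F_R\text{ for all }x\in\g,\ m>0\}&\text{if }\Box>0,\\
\big((F_R\cap\Sing M)+\n F_{R-1}\big)\cap M_{h,\mu}&\text{if }\Box\le0.\end{cases}$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Both Laplacians are nonnegative, so $\Delta_A>0$ if $\Box>0$, and $\Delta_B>0$ if $\Box<0$. Moreover $\{d,A^\dagger\}=\Delta_A$, so the homology of $d$ is that of the subcomplex $\Ker\Delta_A$. If $\Box=0$, then $d$ vanishes on this subcomplex.

(2) A nonzero singular vector $v\in M_{h,\mu}$ satisfies $\Box v=dd^*v=0$, so $\Box=0$. Then $\Delta_Av=\{A,d^*\}v=0$, so $v\in\mathcal H$. Conversely $d^*$ kills $\mathcal H$. Thus $\Sing M$ is graded by the degree, and the form is nondegenerate on it. Its orthogonal complement is $\n M$.

(3) In both cases one inclusion is clear. Let $\Box>0$ and suppose that $d^*v$ has components of degree at most $R$ only. If the top component $v_p$ of $v$ had degree $p>R$, then $A^\dagger v_p=0$, contradicting $\Delta_A>0$. Now let $\Box\le0$. Then $M_{h,\mu}=(\Sing M\cap M_{h,\mu})\oplus B\K_1(h,\mu)$. For $y\in\K_1$ of degree $R-1$ we have $By\equiv dy$ modulo $F_{R-1}$, and we conclude by induction on $R$.
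\end{proof}

\subsection{Proof of Theorem \ref{main-hodge}}
By Lemma \ref{kahler} (3) and induction on $h$, the filtration $F$ is unique. Hence so is $M^R=F_R\cap F_{R-1}^\perp$.

To prove existence, put the top component in degree $0$. Assume that the decomposition has been constructed in all weights less than $h$, and that property (2) holds whenever both sides have weight less than $h$. Fix $\mu$ and write $\K_i$ for $\K_i(h,\mu)$. For $i\ge1$ the space $\K_i$ involves only weights of $M$ less than $h$. So it is graded by the degree, and $A,B:\K_{i+1}\to\K_i$ are defined. The relations \eqref{rel1} hold for maps $\K_{i+2}\to\K_i$ with $i\ge1$, and \eqref{rel2} holds on $\K_i$ for $i\ge2$.

Put
$$Z=\K_1\cap\Ker A^\dagger\cap\Ker B^\dagger,\qquad P=\K_2\cap\Ker A^\dagger\cap\Ker B^\dagger.$$
These are $\g$-submodules graded by the degree. On $\K_2$ the relations just listed give
$$A^\dagger BB^\dagger=-BA^\dagger B^\dagger=BB^\dagger A^\dagger,\qquad A^\dagger B^\dagger B=-B^\dagger A^\dagger B=B^\dagger BA^\dagger.$$
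So $\Delta_B$ commutes with $A^\dagger:\K_2\to\K_3$. It also commutes with $B^\dagger$, and hence preserves $P$. Let $p\in P$ be a homogeneous eigenvector, with $\Delta_Bp=bp$. Then $\Delta_Ap=ap$ with $a=b+\Box$, both $a$ and $b$ are nonnegative, and
\begin{equation}\label{prim}
A^\dagger Ap=ap,\qquad B^\dagger Bp=bp,\qquad A^\dagger Bp=B^\dagger Ap=0.
\end{equation}
We have $\K_1=Z+A\K_2+B\K_2$ and $\K_2=P+A\K_3+B\K_3$. Therefore
\begin{equation}\label{K1}
\K_1=Z+AP+BP+AB\K_3.
\end{equation}
The map $d:\K_1\to M_{h,\mu}$ is onto, because $M$ is generated by its top component. It kills $d\K_2$, which contains $Ap+Bp$ and $AB\K_3=dB\K_3$. Thus
$$M_{h,\mu}=dZ+dBP,\qquad dAp=-dBp.$$

We compute the form on these vectors from the identity $d^*d=\Box-dd^*$ on $\K_1$. For $z\in Z$ it gives $d^*dz=\Box z$. By \eqref{prim} we have $d^*Bp=-bp$, so $d^*dBp=bAp+aBp$. If $p$ has degree $R$, it follows that for all $z'\in Z$ and $p'\in P$
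\begin{equation}\label{gram}
(dz',dz)=\Box\,(z',z),\quad (dz',dBp)=0,\quad (dBp',dBp)=(-1)^{R+1}ab\,\langle p',p\rangle.
\end{equation}
Now define
$$M_{h,\mu}^R=dBP^{R-1}+\begin{cases}dZ^R&\text{if }\Box\ge0,\\ dZ^{R-1}&\text{if }\Box<0.\end{cases}$$
By \eqref{gram} these $\g$-submodules are mutually orthogonal, and $(-1)^R(\cdot,\cdot)$ is positive semidefinite on $M^R_{h,\mu}$. They span $M_{h,\mu}$, on which the form is nondegenerate. So their sum is direct and the forms are definite.

Finally, $d$ sends the part of degree $R$ of each summand in \eqref{K1} into $M^R\oplus M^{R+1}$. Since $d(x_{-m}\otimes v)=x_{-m}v$, this is property (2) in weight $h$. The induction is complete.

Suppose that $V_k(\g)$ has an $R$-filtration $F$. The currents lie in $F_1$. So $x_m$ preserves $F_R$ for $m\ge0$, and $x_{-m}F_R\subset F_{R+1}$. By adjointness $x_{-m}$ preserves $F_R^\perp$ for $m\ge0$. Hence the spaces $F_R\cap F_{R-1}^\perp$ form a Hodge decomposition, and the last assertion follows from uniqueness. \qed

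\subsection{Hodge characters}
Put
$$\ch_tM=\sum_{h,R}t^Rq^h\ch M_h^R,\qquad \Pi_t=\prod_{m\ge1}\prod_\alpha(1-tq^me^\alpha),$$
where $\alpha$ runs over the weights of $\g$, counted with multiplicity.

\begin{cor}\label{euler}
Let $M=L_k(\lambda)$. Let $\epsilon_A$ and $\epsilon_B$ be the coefficients of $q^h$ times the irreducible character of highest weight $\mu$ in $\Pi_1\ch_tM$ and in $\Pi_t\ch_tM$, respectively. Then $\epsilon_A=0$ if $\Box>0$, and $\epsilon_B=0$ if $\Box<0$. If $\Box=0$ and the $d$-homology of $\K(h,\mu)$ is concentrated in $\K_i$, then $\epsilon_B=t^i\epsilon_A$.
\end{cor}

\begin{proof}
The differential $A$ preserves $R$, while $B$ preserves $R+i$ on $\bigoplus_i\K_i$. So $\epsilon_A$ and $\epsilon_B$ are the graded Euler characteristics of $A$ and $B$. Apply Lemma \ref{kahler} (1).
\end{proof}

\begin{cor}\label{negative}
If $\kappa<0$, then $V_k(\g)$ is the universal affine vertex algebra, $F$ is its PBW filtration, and $\ch_tV_k(\g)=\Pi_t^{-1}$.
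\end{cor}

\begin{proof}
Here $\Box(h,\mu)<0$ for all $h>0$. So the universal algebra has no singular vector of positive weight, and Lemma \ref{kahler} (3) gives $F_R=\C\vac+\n F_{R-1}$ for $R\ge0$.
\end{proof}

\section{Collapsing levels and proof of Theorem \ref{main-gu} (1)}\label{sect-crit}

In this section $V=V_k(\g)$ with $-h^\vee<k<0$, and $F$ is the filtration given by Theorem \ref{main-hodge}. It satisfies (c) of Definition \ref{def-gu}. It is stable under the involution, by Lemma \ref{kahler} (3).

\subsection{Symbols}
An operator $X$ on $V$ has \emph{order at most $r$} if $XF_R\subset F_{R+r}$ for all $R$. We then write $\sigma_r(X)$ for the induced operator of degree $r$ on $\gr V=\bigoplus_RV^R$. Every $x_n$ has order at most $1$, and order at most $0$ if $n\ge0$. So $\g[\zeta]$ acts on $\gr V$ through $\sigma_0$, and the symmetric algebra $S(\n)$ acts through $\sigma_1$. For $m\ge0$,
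\begin{equation}\label{poisson}
[\sigma_0(x_m),\sigma_1(y_n)]=\sigma_1([x,y]_{m+n}),
\end{equation}
and the right hand side vanishes if $m+n\ge0$.

\begin{lemma}\label{order}
Every $L_n$ has order at most $1$, and $F$ satisfies (a) of Definition \ref{def-gu}.
\end{lemma}

\begin{proof}
If $n\ge-1$, each term of the Sugawara formula for $L_n$ contains at most one negative mode, so $L_n$ has order at most $1$. Let $r\ge2$ and $v\in F_R\cap V_{h,\mu}$. We prove that $L_{-r}v\in F_{R+1}$ by induction on $h$, using Lemma \ref{kahler} (3).

If $\Box(h,\mu)<0$, then $v$ is a sum of vectors $x_{-m}w$ with $w\in F_{R-1}$ of smaller weight. For these, $L_{-r}x_{-m}w=x_{-m}L_{-r}w+mx_{-m-r}w$ lies in $F_{R+1}$. If $\Box(h,\mu)\ge0$, then $\Box(h+r,\mu)>0$, because $\kappa>0$. For $m>0$ the vector $x_mL_{-r}v=L_{-r}x_mv+mx_{m-r}v$ lies in $F_{R+1}$, and hence so does $L_{-r}v$.

In particular $\omega\in F_1$. Clearly $V_n\subset F_n$. The form is negative definite on $V_1$, so $V_1\cap F_0=0$. Suppose that $0\ne v\in F_0$ has the smallest possible positive weight $n$. Then $n\ge2$, and $x_mv=0$ for $0<m<n$. Since $\g\otimes\zeta$ generates $\zeta\g[\zeta]$, the vector $v$ is singular, which is impossible. So $F_0=\C\vac$.
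\end{proof}

\begin{lemma}\label{inj}
The operator $E=\sigma_1(e_{-1})$ is injective on $\gr V$.
\end{lemma}

\begin{proof}
Identify $\gr V$ with $V$, and write $e_{-1}=E_0+E$ with $E_0$ of degree $0$. Then $(e^*)_1=E_0^\dagger-E^\dagger$. The components of degree $1$ and $0$ of $[(e^*)_1,e_{-1}]=k-\theta^\vee$ are
\begin{equation}\label{sl2}
[E_0^\dagger,E]=0,\qquad [E_0^\dagger,E_0]-[E^\dagger,E]=k-\theta^\vee.
\end{equation}
Let $\mathcal T$ be the space of vectors killed by some power of $E$. It is graded by weight and degree, and by \eqref{poisson} it is stable under $\g[\zeta]$. Suppose that $\mathcal T\ne0$, and choose a $\g$-highest weight vector $v$ in its lowest weight component. Then $E_0^\dagger v=0$. Every $w=E^Nv$ therefore satisfies $E_0^\dagger w=0$ and $\theta^\vee w=\nu w$ with $\nu\ge0$. By \eqref{sl2},
$$\|Ew\|^2=(\nu-k)\|w\|^2+\|E_0w\|^2+\|E^\dagger w\|^2\ge-k\|w\|^2.$$
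So $E^Nv\neq0$ for all $N$, a contradiction.
\end{proof}

Let $\mathcal D$ be the algebra of operators on $\gr V$ generated by all $\sigma_1(x_n)$ and $\sigma_1(L_n)$. It is commutative, since the commutator of any two of the $x_n$, $L_n$ has order at most $1$.

\begin{proposition}\label{criterion}
Assume that for each $w\in\gr V$ there is $N$ with $E^Nw\in\mathcal D\vac$. Then $F$ is an $R$-filtration.
\end{proposition}

\begin{proof}
It remains to prove (b). By the hypothesis and Lemma \ref{inj},
\begin{equation}\label{star}
\text{an operator on $\gr V$ which commutes with $\mathcal D$ and kills $\vac$ is zero.}
\end{equation}
In particular $\sigma_1(L_n)=0$ for $n\ge-1$. So if $a$ is a current or $a=\omega$, then $a_{(j)}$ has order at most $0$ for all $j\ge0$.

Let $0\ne v\in V$. Its field is a sum of normally ordered products of derivatives of currents. So there is a least integer $r\ge0$ such that all $v_{(n)}$ have order at most $r$. For $a$ as above and $j\ge0$, the operator
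$$(a_{(j)}v)_{(n)}=\sum_{i=0}^j(-1)^i\binom ji[a_{(j-i)},v_{(n+i)}]$$
has order at most $r$. Hence so does
$$[a_{(m)},v_{(n)}]=\sum_{j\ge0}\binom mj(a_{(j)}v)_{(m+n-j)},\qquad m\in\Z.$$
This means that every $\sigma_r(v_{(n)})$ commutes with $\mathcal D$.

For $n\ge0$ we have $v_{(n)}\vac=0$, so $v_{(n)}$ has order at most $r-1$ by \eqref{star}. Suppose that $v\in F_{r-1}$. Then also $v_{(-n-1)}\vac=L_{-1}^nv/n!\in F_{r-1}$ for all $n\ge0$. By \eqref{star} all the symbols $\sigma_r(v_{(n)})$ would vanish, contradicting the choice of $r$. Thus $v\in F_p$ implies $r\le p$, and (b) follows.
\end{proof}

\subsection{Standard vectors}
We grade $V$ by the eigenvalues $\Delta$ of $L_0-\eta_0$, and write $V[\Delta]_n$ for the part of conformal weight $n$ in the eigenspace $V[\Delta]$. For $y\in\g_j$, the mode $y_{-m}$ raises $\Delta$ by $m-j$. This number is positive for $m\ge1$, except for $e_{-1}$, where it is $0$.

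Choose a basis of $\p$ consisting of $\eta$, $e$ and a basis of $\g_{1/2}$. Let $\xi_1,\xi_2,\dots$ be the modes $y_{-m}\ne e_{-1}$, with $m\ge1$ and $y$ in this basis. Write $\xi^\alpha$ for an ordered monomial in them, and $|\alpha|$ for its length.

Assume now that we are in case (1) or (2) of Theorem \ref{main-gu}, and let $s$ be as in Subsection \ref{sub-min}. The \emph{standard vectors} are
$$e_{-1}^a\,\xi^\alpha L_{-\pi}\vac,\qquad a\ge0,\ \pi\in\mathcal B_s.$$
Such a vector lies in $F_R$ for $R=a+|\alpha|+l(\pi)$, which we call its \emph{nominal degree}. Its class in $F_R/F_{R-1}$, which we call its \emph{symbol}, lies in $\mathcal D\vac$.

\begin{lemma}\label{span}
For fixed $\Delta$ and all large $n$, the space $V[\Delta]_n$ is spanned by standard vectors.
\end{lemma}

\begin{proof}
Let $\overline V$ be the associated graded algebra of $V$ for the PBW filtration. It is a quotient of the jet algebra of $R_V$, and $L_{-m}$ acts on it as a nonzero multiple of $\partial^{m-2}\overline\omega$ for $m\ge2$. By \eqref{slice}, the algebra $\overline V/(e_{-1}-1,\xi_1,\xi_2,\dots)$ is a quotient of the jet algebra of $\C[T]/(T^s)$. By Subsection \ref{sub-ag} it is spanned by the classes of $L_{-\pi}\vac$, $\pi\in\mathcal B_s$. The $\xi_i$ raise $\Delta$, so by the graded Nakayama lemma the classes of $\xi^\alpha L_{-\pi}\vac$ span $\overline V/(e_{-1}-1)$.

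Now $\overline V[\Delta]$ is a finitely generated $\C[e_{-1}]$-module, graded by $n$. Its quotient by the span of the classes of the standard vectors is a graded module on which $e_{-1}-1$ is surjective. This quotient is therefore finite dimensional.
\end{proof}

By Proposition \ref{criterion}, to prove that $V$ is graded unitary it now suffices to check the following:
\begin{equation}\label{goal}
\text{for fixed $\Delta$ and large $n$, the symbols of standard vectors span $\gr V[\Delta]_n$.}
\end{equation}

\subsection{Proof of Theorem \ref{main-gu} (1)}
Here $s=1$, so the standard vectors are the $e_{-1}^a\xi^\alpha\vac$. By Lemma \ref{span}, to prove \eqref{goal} it is enough to show that their symbols are linearly independent. Equivalently, we must show that the annihilator $I$ of $\vac\in\gr V$ in the polynomial ring $\C[E,\xi_1,\xi_2,\dots]\subset S(\n)$ is zero.

Let $y\mapsto y^\vee$ denote the dual basis of $\p$, so that $\psi([y^\vee,y'])=\delta_{y,y'}$. For $\xi_i=y_{-m}$ put $D_i=\sigma_0((y^\vee)_{m-1})$. Let $\Delta_i>0$ be the amount by which $\xi_i$ raises $\Delta$; then $D_i$ lowers $\Delta$ by $\Delta_i$. By \eqref{poisson}, $D_i$ acts on our polynomial ring as a derivation, and
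$$[D_i,E]=0,\qquad [D_i,\xi_l]=\delta_{il}E\quad\text{if }\Delta_l\le\Delta_i.$$
Since $D_i\vac=0$, this derivation preserves $I$.

Suppose that $I\ne0$. Choose $0\ne\phi\in I$, homogeneous for $\Delta$ and of the least possible $\Delta$. By Lemma \ref{inj}, $\phi\notin\C[E]$. Among the variables occurring in $\phi$, let $\xi_i$ have the largest $\Delta_i$. Then $[D_i,\phi]=E\,\partial\phi/\partial\xi_i$ is a nonzero element of $I$ with smaller $\Delta$. This contradiction completes the proof. \qed

\section{The vertex algebra $V_{-2+2/u}(sl(2))$ and proof of Theorem \ref{main-gu} (2)}\label{sect-sl2}

In this section $u=2s+1\ge3$ and $V=V_{-2+2/u}(sl(2))$. Only integer spins occur in $V$. Let $\chi_j=z^{2j}+z^{2j-2}+\dots+z^{-2j}$ be the character of spin $j$, and put
$$h_j=u\,\frac{j(j+1)}2,\qquad \beta=tq.$$
In conformal weight $n$ and spin $j$ we have $\Box=\kappa(n-h_j)$. Also $\Pi_t=(\beta,\beta z^2,\beta z^{-2})_\infty$.

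\subsection{Rogers polynomials}
The Rogers (continuous $q$-ultraspherical) polynomials are
$$C_n(z)=\sum_{i=0}^n\frac{(\beta)_i(\beta)_{n-i}}{(q)_i(q)_{n-i}}z^{n-2i}.$$
We use the following standard facts \cite[Ch.~7]{GR}, \cite[Ch.~2]{Ch}, in which $\mathrm{CT}$ is the constant term in $z$:
\begin{gather}
\tfrac12\mathrm{CT}\Big(\frac{(z^2,z^{-2})_\infty}{(\beta z^2,\beta z^{-2})_\infty}C_mC_n\Big)=\delta_{mn}\frac{(\beta)_\infty^2(\beta^2)_n}{(q,\beta^2)_\infty(q)_n(1-\beta q^n)},\label{orth}\\
C_n(\beta^{\pm1/2})=\beta^{-n/2}(\beta^2)_n/(q)_n,\label{eval}\\
YC_n=(q^{-n/2}+\beta q^{n/2})C_n.\label{eigen}
\end{gather}
Here $Y$ is the operator
$$Yf(z)=\frac{1-\beta z^2}{1-z^2}f(q^{1/2}z)+\frac{1-\beta z^{-2}}{1-z^{-2}}f(q^{-1/2}z).$$
Moreover, if $X$ denotes multiplication by $z+z^{-1}$, then $XC_n$ is a linear combination of $C_{n+1}$ and $C_{n-1}$.

We also need the limit $d\to\infty$ of Rogers' ${}_6\phi_5$ summation \cite[(II.20)]{GR}:
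\begin{equation}\label{rogers}
\sum_{n\ge0}\frac{1-aq^{2n}}{1-a}\frac{(a,b,c)_n}{(q,aq/b,aq/c)_n}q^{\binom n2}\Big(-\frac{aq}{bc}\Big)^n=\frac{(aq,aq/bc)_\infty}{(aq/b,aq/c)_\infty}.
\end{equation}
Take $a\to1$, $b=\beta q^m$, $c=q^{-m}$ in \eqref{rogers}. Combining the terms $r$ and $-r$ in the following sum, we obtain
\begin{equation}\label{base}
\sum_{r=-m}^m(-1)^rq^{r(r-1)/2}\frac{(\beta)_{m-r}(\beta)_{m+r}}{(q)_{m-r}(q)_{m+r}}=(-\beta)^mq^{m(m-1)/2}\frac{(\beta)_m}{(q)_m}.
\end{equation}
Taking instead $a=\beta q^{2r}$, $b=\beta$, $c\to\infty$, we obtain the coefficient of $z^{\pm2r}$ in
\begin{equation}\label{theta}
\sum_{r\in\Z}q^{r^2}z^{2r}=\frac{(q)_\infty}{(\beta)_\infty}\sum_{m\ge0}q^{m^2}(1-\beta q^{2m})C_{2m}(z).
\end{equation}

Define a linear functional $\ell_s$ on even symmetric Laurent polynomials by
$$\ell_s(C_{2m})=\gamma_m:=(-1)^mt^{(s+1)m}q^{h_m}\frac{(\beta)_m}{(q)_m}.$$

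\begin{lemma}\label{poly}
The function $\ell_s(\chi_j)$ is a polynomial in $q$ of degree $h_j$, with leading coefficient $(-1)^jt^{sj}$.
\end{lemma}

\begin{proof}
Let $\tau$ be the operator on symmetric Laurent polynomials defined by $\tau C_n=\beta^{n/2}q^{n^2/4}C_n$. (It comes from the action of the modular group on the double affine Hecke algebra \cite{Ch}.) Then $\ell_s=\ell_0\circ\tau^s$, where $\ell_0$ is defined by the same formula with $u=1$. By \eqref{base},
$$\ell_0\Big(\sum_rf_rz^{2r}\Big)=\sum_r(-1)^rq^{r(r-1)/2}f_r.$$
Applying both sides to $C_n$ and using \eqref{eigen}, we find
$$\tau X\tau^{-1}=\beta^{-1/2}q^{1/4}\,\frac{q^{1/2}YX-XY}{q-1}.$$
The right hand side sends $f$ to
$$\beta^{-1/2}q^{1/4}\,\frac{g(z)-g(z^{-1})}{z^{-1}-z},\qquad g(z)=(1-\beta z^2)f(q^{1/2}z).$$
So it preserves the symmetric Laurent polynomials with coefficients in $\C[t^{\pm1/2},q^{\pm1/4}]$. Since $\tau(X^n1)=(\tau X\tau^{-1})^n1$, the operator $\tau$ preserves them too. Hence $\ell_s(\chi_j)\in\C[t^{\pm1/2},q^{\pm1/4}]$. On the other hand $C_{2m}=\chi_m+O(q)$, so $\ell_s(\chi_j)$ is a power series in $q$. It is therefore a polynomial.

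Let $P_{2m}=\frac{(q)_{2m}}{(\beta)_{2m}}C_{2m}$ be the monic polynomial. As $q\to\infty$ with $t$ fixed, $P_{2m}\to\chi_m$. Thus $\chi_j=\sum_{m\le j}e_{jm}P_{2m}$, where $e_{jj}=1$ and the $e_{jm}$ are bounded as $q\to\infty$. Finally $\ell_s(P_{2m})\sim(-1)^mt^{sm}q^{h_m}$ as $q\to\infty$, which gives the degree and the leading coefficient.
\end{proof}

\subsection{The Hodge character}

\begin{theorem}\label{char}
We have
$$\ch_tV=\frac1{\Pi_t}\sum_{m\ge0}b_mC_{2m}(z),\qquad b_m=\gamma_m\,(1-\beta q^{2m})\frac{(q)_{2m}(\beta^2q^{2m})_\infty}{(\beta)_\infty}.$$
For an even symmetric Laurent polynomial $f$, the coefficient of $\chi_0$ in $f\,\P i_1\ch_tV$ is $\ell_s(f)$.
\end{theorem}

\begin{proof}
Consider the following conditions on a series $H=\sum_{n,j}H_{nj}(t)q^n\chi_j$ with constant term $1$:
\begin{enumerate}
\item[(i)] for $n>h_j$, the coefficient of $q^n\chi_j$ in $\Pi_1H$ vanishes;
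\item[(ii)] for $n<h_j$, its coefficient in $\Pi_tH$ vanishes;
\item[(iii)] for $n=h_j$, its coefficient in $\Pi_tH$ is $t^j$ times its coefficient in $\Pi_1H$.
\end{enumerate}
At most one series satisfies them. Indeed, a term $\delta(t)q^n\chi_j$ of lowest order in the difference of two solutions is unchanged on multiplying by $\Pi_1$ or by $\Pi_t$. As $n>0$, one of the three conditions forces $\delta=0$.

The series $\ch_tV$ is a solution. At our level, the maximal submodule of the Weyl module of spin $j\in\Z_{\ge0}$ is the irreducible module of spin $j+1$ (see \cite[\S2]{MY}). So $V$ has a resolution by Weyl modules whose $i$-th term has spin $i$, and $H_i(\n,V)$ is irreducible of spin $i$. Now (i)--(iii) follow from Corollary \ref{euler}.

Let $H$ be the series in the statement. We have $b_m=(-1)^mt^{(s+1)m}q^{h_m}(1+O(q))$, and $C_{2m}=\chi_m+O(q)$ involves only the $\chi_j$ with $j\le m$. This gives (ii), and shows that the coefficient of $q^{h_j}\chi_j$ in $\Pi_tH$ is $(-1)^jt^{(s+1)j}$. The coefficient of $\chi_0$ in $f\Pi_1H$ is
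$$\tfrac12\mathrm{CT}\big((q,z^2,z^{-2})_\infty fH\big).$$
By \eqref{orth} it equals $\gamma_m$ for $f=C_{2m}$, so it equals $\ell_s(f)$ in general. In particular, the coefficient of $\chi_j$ in $\Pi_1H$ is $\ell_s(\chi_j)$. Conditions (i) and (iii) now follow from Lemma \ref{poly}.
\end{proof}

\subsection{Proof of Theorem \ref{main-gu} (2)}
We verify \eqref{goal}. Put $y=\beta z^2$. A vector of conformal weight $n$, degree $R$ and $\eta$-eigenvalue $j$ contributes $q^\Delta t^{R-j}y^j$ to $\ch_tV$, where $\Delta=n-j$. By Theorem \ref{char},
$$(1-y)\ch_tV=\frac{\sum_mb_mC_{2m}\big((y/\beta)^{1/2}\big)}{(\beta,qy,\beta^2/y)_\infty}.$$
The $m$-th term is $O(q^{h_m-m})$, so the coefficient of each $q^\Delta$ is a Laurent polynomial in $y$. It follows that for fixed $\Delta$ the polynomial $\sum_Rt^{R-j}\dim V[\Delta]^R_n$ is independent of $n$ for large $n$. Its value is the coefficient of $q^\Delta$ in the above series at $y=1$. By \eqref{eval} and \eqref{AG}, the series at $y=1$ is
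\begin{equation}\label{stable}
\frac1{(q,\beta)_\infty}\cdot\frac1{(\beta)_\infty}\sum_{m\ge0}\beta^{-m}(1-\beta q^{2m})\gamma_m=\frac{G_s}{(q,\beta)_\infty}.
\end{equation}

Now count the standard vectors in the same way, using their nominal degrees. The mode $e_{-m}$ contributes $q^{m-1}$, the mode $\eta_{-m}$ contributes $tq^m$, and $L_{-\pi}$ contributes $t^{l(\pi)}q^{|\pi|}$. The result is again \eqref{stable}.

So for large $n$ the number of standard vectors of nominal degree $R$ in $V[\Delta]_n$ equals $\dim V[\Delta]_n^R$. By Lemma \ref{span} they span $V[\Delta]_n$, hence form a basis. Those of nominal degree at most $R$ are then a basis of $F_R\cap V[\Delta]_n$. This proves \eqref{goal}. \qed

\section{Cosets and proof of Theorem \ref{main-gu} (3)}\label{sect-vir}

\subsection{Polarization of a coset}
In the next proposition $\g$ is arbitrary, and $M$ need not be conformal.

\begin{proposition}\label{coset}
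Let $M$ be a Hermitian module with $\kappa>0$, equipped with a Hodge decomposition, and let $U=M^{\g[\zeta]}$. There is an orthogonal decomposition $U=\bigoplus_{R\in\Z_{\ge0}}U^R$ into graded subspaces such that
\begin{enumerate}
\item $(-1)^R(\cdot,\cdot)$ is positive definite on $U^R$;
\item $U\cap F_R\subset\bigoplus_{p\le R}U^p$;
\item $\sum_{R,h}t^Rq^h\dim U^R_h$ is the coefficient of the trivial character in $\Pi_1\ch_tM$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the BRST complex.} Let $k'=-k-2h^\vee$ and $M'=M\otimes V_{k'}(\g)$. This is a module of level $-2h^\vee$ with a Hodge decomposition. By Corollary \ref{negative}, $\ch_tM'=\Pi_t^{-1}\ch_tM$.

Let $\Lambda$ be the Fock space of odd operators $b_n^a,c_n^a$, $n\ne0$, with $\{b^a_m,c^b_n\}=\delta_{ab}\delta_{m,-n}$ and all other anticommutators zero. The positive modes kill its vacuum. The relative semi-infinite complex is $\mathcal C=(M'\otimes\Lambda)^\g$, with differential \cite{FGZ}
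$$Q=\sum_{a,\,n\ne0}c^a_{-n}J^a_n-\frac i2\sum_{a,b,c}\ \sum_{m,n,m+n\ne0}f^{abc}c^a_{-m}c^b_{-n}b^c_{m+n}.$$
Its weight spaces are finite dimensional. The ghost number $\mathrm{gh}$ is $1$ for $c$ and $-1$ for $b$.

The module $V_{k'}(\g)$ is induced from the trivial $\g[\zeta]$-module. By the semi-infinite Shapiro lemma \cite{Vo}, $H^i(\mathcal C,Q)\cong H^i(\zeta\g[\zeta],M)^\g$. Since $\kappa>0$, the eigenvalues of $L_0$ on $M$ are nonnegative, being of the form $c_\mu/2\kappa+n$ with $n\in\Z_{\ge0}$. So \eqref{kostant} is invertible on $\K_i^\g$ for $i>0$. Therefore the cohomology of $Q$ lies in ghost number $0$, and $v\mapsto v\otimes\vac\otimes\vac$ identifies $U$ with it.

Give $\Lambda$ the Hermitian form with $(\vac,\vac)=1$ for which $b^a_n$, $c^a_n$ are adjoint to $b^a_{-n}$, $c^a_{-n}$. Then $Q$ is self-adjoint, so the form descends to cohomology, and the above identification is an isometry.

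\emph{Step 2: a second differential.} Put $\tilde c^a_n=-inc^a_n$. It is adjoint to $\tilde c^a_{-n}$, and $\{b_m^a,\tilde c^b_n\}=im\delta_{ab}\delta_{m,-n}$. So $SL(2)$ acts on $\Lambda$, fixing the vacuum and acting on each pair $(b_n^a,\tilde c_n^a)$ by the standard representation. This action commutes with $\g$, and its weight is the ghost number.

The raising operator $b\mapsto\tilde c$ sends $Q$ to a multiple of
$$\sum_{a,b,c}\ \sum_{l+m+n=0}n\,f^{abc}c^a_lc^b_mc^c_n.$$
This vanishes, because $\sum_{a,b,c}f^{abc}c^a_lc^b_mc^c_n$ is symmetric in $l,m,n$. As $Q$ has ghost number $1$, it generates a two-dimensional $SL(2)$-module of operators on $\mathcal C$. All elements of this module square to zero. Let $w\in SL(2)$ be given by $b\mapsto\tilde c$, $\tilde c\mapsto-b$, and put $\widetilde Q=w^{-1}Qw$. Then $Q$ and $\widetilde Q$ span the module, and
\begin{equation}\label{QQ}
\{Q,\widetilde Q\}=0.
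\end{equation}

\emph{Step 3: K\"ahler identities.} Extend the degree $R$ to $\mathcal C$ by giving each negative ghost mode degree $\frac12$. This grading is $SL(2)$-invariant. By the definition of a Hodge decomposition, $Q=Q_++Q_-$ with $Q_\pm$ of degree $\pm\frac12$. Likewise $\widetilde Q=\widetilde Q_++\widetilde Q_-$. The form
$$\langle v,v'\rangle=\big(v,(-i)^{2R}wv'\big)$$
is positive definite. Indeed it is so on $M'$, and the vectors $b^a_{-m}\vac$, $\tilde c^a_{-m}\vac$ are orthogonal for it, of square norm $m$. With respect to this form,
$$Q_+^\dagger=-i\widetilde Q_-,\qquad Q_-^\dagger=i\widetilde Q_+.$$
The homogeneous components of \eqref{QQ} thus read
$$\{Q_+,Q_-^\dagger\}=\{Q_-,Q_+^\dagger\}=0,\qquad\{Q_+,Q_+^\dagger\}=\{Q_-,Q_-^\dagger\}.$$
Hence $\{Q,Q^\dagger\}=2\{Q_+,Q_+^\dagger\}$ preserves the degree. Its kernel $\mathcal H$ is graded by the degree, and represents the cohomology of both $Q$ and $Q_+$. Let $U^R$ correspond to $\mathcal H^R$.

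The space $\mathcal H$ is the common kernel of $Q_\pm$ and $\widetilde Q_\pm$, so it is stable under $SL(2)$. It lies in ghost number $0$, so $SL(2)$ acts trivially on it and its degrees are integers. This gives (1). The orthogonal projection onto $\mathcal H$ preserves the degree, which gives (2).

Finally, $Q_+$ preserves $R-\frac12\mathrm{gh}$. For this grading, the character of $\Lambda$ weighted by $(-1)^{\mathrm{gh}}$ is $\Pi_1\Pi_t$. Taking the Euler characteristic of $Q_+$, we get (3).
\end{proof}

\subsection{Proof of Theorem \ref{main-gu} (3)}
Let $u=2s+1\ge3$ and let $V$ be as in Section \ref{sect-sl2}. We prove the statement for $\Vir_{2,u+2}$. Apply Proposition \ref{coset} to
$$M=V\otimes V_1(sl(2)).$$
The second factor is unitary, so it lies in degree $0$. Its character is $(q)_\infty^{-1}\sum_rq^{r^2}z^{2r}$. By Theorem \ref{char}, \eqref{theta} and \eqref{AG},
\begin{equation}\label{chU}
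\sum_{R,h}t^Rq^h\dim U^R_h=\frac1{(\beta)_\infty}\sum_{m\ge0}q^{m^2}(1-\beta q^{2m})\gamma_m=G_{s+1}.
\end{equation}

The commutant $U$ contains the coset Virasoro vector $\omega'$ \cite{GKO}, of central charge
$$1-\frac6{\kappa(\kappa+1)}=c_{2,u+2},\qquad\kappa=\frac2u.$$
The subalgebra generated by $\omega'$ maps onto $\Vir_{2,u+2}$, whose character is $G_{s+1}|_{t=1}$. By \eqref{chU}, $U=\Vir_{2,u+2}$. The form on $U$ is the invariant one, since the modes $L'_n$ and $L'_{-n}$ of $\omega'$ are adjoint.

The vector $\omega'$ is a linear combination of the Sugawara vectors of the two factors and of $\sum_aJ^a_{-1}\vac\otimes J^a_{-1}\vac$. By Lemma \ref{order}, each $L'_n$ has order at most $1$ on $M$. By Proposition \ref{coset} (2), every vector $L'_{-n_1}\cdots L'_{-n_r}\vac$ with $r\le R$ lies in $\bigoplus_{p\le R}U^p$. By \eqref{chU} and Subsection \ref{sub-ag}, those indexed by $\mathcal B_{s+1}$ already form a basis of this space.

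So $\bigoplus_{p\le R}U^p$ is the space $F_R$ in the statement, and (c) of Definition \ref{def-gu} follows from Proposition \ref{coset} (1). Property (a) is clear. Property (b) is the usual property of the PBW filtration on the enveloping vertex algebra of a Lie conformal algebra, and it passes to quotients. \qed

\section{Semisimplicity of conformal embeddings}\label{sect-conf}

\begin{theorem}\label{semisimple}
Let $M$ be a conformal Hermitian module with a Hodge decomposition. Then $M$ is an orthogonal direct sum of irreducible submodules, each of which is graded by the degree.
\end{theorem}

\begin{proof}
By Lemma \ref{kahler} (2), $\Sing M$ is an orthogonal sum of irreducible $\g$-modules, each homogeneous for weight and degree. The $\ga$-submodules which they generate are mutually orthogonal. Since $M=\Sing M\oplus\n M$, they span $M$ and contain no further singular vectors. So they are irreducible.

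Give each of them the decomposition of Theorem \ref{main-hodge}, shifted by the degree of its top component. We obtain a second Hodge decomposition of $M$, which agrees with the given one on $\Sing M$. By Lemma \ref{kahler} (3) the two coincide.
\end{proof}

\begin{cor}\label{conf}
Let $W$ be a graded unitary vertex algebra. Let $\mathfrak a\subset W_1$ be a simple Lie subalgebra, stable under the involution, whose affine vertex subalgebra $\mathcal V(\mathfrak a)$ is conformally embedded in $W$. Then $\mathcal V(\mathfrak a)$ is simple and graded unitary, and $W$ is a direct sum of irreducible $\mathcal V(\mathfrak a)$-modules.
\end{cor}

\begin{proof}
The form is negative definite on $W_1$, so the involution defines a compact real form of $\mathfrak a$ and the level is real. As at the end of the proof of Theorem \ref{main-hodge}, the spaces $F_R\cap F_{R-1}^\perp$ form a Hodge decomposition of the $\widehat{\mathfrak a}$-module $W$. Apply Theorem \ref{semisimple}. The summand containing $\vac$ is $\mathcal V(\mathfrak a)$. It is graded by the degree, so the restriction of $F$ to it is an $R$-filtration.
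\end{proof}

The Lie algebras of types $G_2$ and $B_3$ give conformal embeddings in $V_{-2}(D_4)$, and that of type $F_4$ gives one in $V_{-3}(E_6)$ \cite{AP}. By Theorem \ref{main-gu} (1) and Corollary \ref{conf}, the vertex algebras $V_{-2}(G_2)$, $V_{-2}(B_3)$ and $V_{-3}(F_4)$ are also graded unitary.

\end{document}
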